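# On the Gaussian growth of local operators in Yang–Baxter integrable spin chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in a spin chain generated by a regular non-degenerate solution of the Yang–Baxter equation, a local operator evolved to a large imaginary time $y$ has norm at most $e^{Cy^2}$. For the XXZ chain with any anisotropy $\Delta\neq0$, we prove a lower bound of the same order for every non-scalar local operator. Its spectral measure therefore has Gaussian tails at every positive temperature. Its Lanczos coefficients are $O(\sqrt n)$ and have geometric mean of order $\sqrt n$.

## 1 Introduction

### 1.1 The physical background

Consider a chain of spins $V=\mathbb C^d$, indexed by $\mathbb Z$, with Hamiltonian $H=\sum_x h_{x,x+1}$, where $h=h^*$. A local operator $O$ evolves into $e^{it\mathcal L}O$, with $\mathcal LO=[H,O]$. In a stationary state $\langle\cdot\rangle$, its autocorrelation is the Fourier transform of a positive measure:
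$$\langle O^*\,e^{it\mathcal L}O\rangle=\int e^{it\omega}\,d\nu_O(\omega).$$
The tails of $\nu_O$ control the rate at which the chain absorbs energy from a fast local drive [1]. They are usually studied through the moments $\mu_{2n}=\int\omega^{2n}d\nu_O$ and the Lanczos coefficients
$$b_n=\frac{\mathcal N_n}{\mathcal N_{n-1}},\qquad \mathcal N_n^2=\min\Big\{\int|Q|^2d\nu_O\ :\ Q\text{ monic of degree }n\Big\}.$$
The $b_n$ are the input of the recursion method [21]. For regular measures, a growth $b_n\sim n^{a}$ corresponds to tails $\exp(-c|\omega|^{1/a})$.

Araki [2] proved that $e^{it\mathcal L}O$ is entire in $t$, with a bound that is doubly exponential in $|t|$. This gives $\mu_{2n}\le(Cn/\ln n)^{2n}$ for large $n$; see also [3, 6, 18]. Parker, Cao, Avdoshkin, Scaffidi and Altman [18] conjectured that non-integrable chains saturate this bound. Cao [9] established this, at the level of moments, for the Ising chain in transverse and longitudinal fields.

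### 1.2 The open problem for integrable chains

Integrable chains are expected to behave differently. In the XX chain, which is equivalent to free fermions, the measure $\nu_{\sigma^z}$ has compact support. At infinite temperature $\nu_{\sigma^x}$ is exactly Gaussian [7, 10], so that $b_n\propto\sqrt n$.

For interacting integrable chains, Gaussian tails and $b_n\sim\sqrt n$ are believed to be the rule. The evidence is numerical. It comes from continued fractions [5], from Lanczos coefficients of the Heisenberg chain [18], and from matrix elements between eigenstates of the XXZ chain [15].

To our knowledge, neither half of this prediction has been proved for a chain that does not reduce to free fermions. The best upper bound available for the Heisenberg chain was the general one, which makes no use of integrability. The Bethe Ansatz expresses $\nu_O$ as a sum over all excitations, and one has to control the contributions in which arbitrarily many particles share the energy transfer.

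### 1.3 The main results

Let $\mathsf P$ be the flip on $V\otimes V$. We call $h$ *Yang–Baxter integrable* if there is a matrix function $\check R$, holomorphic on a disc around $0$, such that
$$\check R(u)=1-iuh+O(u^2),\qquad \check R_{12}(u)\check R_{23}(u+v)\check R_{12}(v)=\check R_{23}(v)\check R_{12}(u+v)\check R_{23}(u),\tag{1.1}$$
and such that the partial transpose $R(u)^{\mathrm t_1}$ of $R=\mathsf P\check R$ is invertible for at least one $u$. The main example is the XXZ chain,
$$h=\tfrac12\big(\sigma^x\otimes\sigma^x+\sigma^y\otimes\sigma^y+\Delta(\sigma^z\otimes\sigma^z-1)\big),\qquad\Delta\in\mathbb R.\tag{1.2}$$

**Theorem 1.1.** *Let $h$ be Yang–Baxter integrable. There is $C>0$ such that, for every operator $O$ supported on $\ell\ge1$ consecutive sites and every $t\in\mathbb C$,*
$$\|e^{it\mathcal L}O\|\le\|O\|\exp\big\{C\,|\mathrm{Im}\,t|\,(|\mathrm{Im}\,t|+\ell)\big\}.\tag{1.3}$$
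*Consequently, in every stationary state and for every $\Omega\geq0$,*
$$\nu_O\big(|\omega|\ge C\ell+\Omega\big)\le2\|O\|^2e^{-\Omega^2/2C}.\tag{1.4}$$

**Theorem 1.2.** *Consider the XXZ chain with $\Delta\ne0$, in its Gibbs state at inverse temperature $\beta\in[0,\infty)$. Let $O$ be a local operator that is not a multiple of the identity, normalised by $\langle O^*O\rangle=1$. There are constants $0<c<C$ such that:*

1. *$(cn)^n\le\mu_{2n}\le(Cn)^n$ for all $n\ge1$;*
2. *$e^{-C\Omega^2}\le\nu_O(|\omega|\ge\Omega)\le e^{-c\Omega^2}$ for all $\Omega\ge C$;*
3. *$b_n\le C\sqrt n$ and $(b_1\cdots b_n)^{1/n}\ge c\sqrt n$ for all $n\ge1$.*

*In particular, for $0<\varepsilon<c$, the proportion of indices $j\le n$ with $b_j<\varepsilon\sqrt n$ is at most $\ln(C/c)/\ln(C/\varepsilon)$.*

The theorem covers the isotropic chain $\Delta=1$. The operator $\sigma^z$ shows that $\Delta=0$ has to be excluded. We do not prove a lower bound on each individual $b_n$, nor the existence of $\lim b_n/\sqrt n$.

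Our use of a two-body energy echoes an idea that Kozlowski [14] used to prove convergence of the form factor series of the Sinh-Gordon model. There the $N$-particle term contains a combinatorial sum that cannot be evaluated. He majorises it by the Boltzmann weight of a two-species gas with pair interactions. Its size is then governed, on the scale $N^2$, by a logarithmic energy.

We consider $N$ auxiliary lines of the transfer matrix acting on $O$. The Yang–Baxter equation bounds their joint action by a product of pair factors, whose energy is $O(N^2)$. Imaginary time $y$ effectively requires only $O(y)$ lines, and this gives (1.3).

For the lower bound we estimate the logarithmic energy of the $N$-magnon form factors of $O$, and show that they are no smaller than $e^{-CN^2}$. Since $N$ magnons can absorb an energy of order $N$, the tails are no thinner than Gaussian. Only the order of these energies matters, so harmonic measures can replace the equilibrium measure computed in [14].

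Several tools are borrowed:

- Quasi-local operators built from a pair of lines appear in [12].
- The inverse of a partially transposed $R$-matrix is standard in the theory of quantum groups [19].
- Residue recursions for form factors and scalar products go back to [13, 20].
- Determinant formulae related to the half-line sums of Section 5 are known [8, 13]. We need only the location of the poles of these sums, which we derive directly.
- Section 7 uses a restricted range inequality of the kind familiar for orthogonal polynomials [17].

### Outline

Section 2 introduces the auxiliary lines. Section 3 bounds $N$ of them by a two-body energy, and Section 4 deduces Theorem 1.1. Section 5 constructs the magnon form factors of the XXZ chain. Section 6 bounds their logarithmic energy from below. Section 7 proves Theorem 1.2. Auxiliary results and notations are collected in the appendices.

## 2 Auxiliary lines in a Yang–Baxter integrable chain

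### 2.1 The $R$-matrix

For the XXZ chain, put $k^2=1-\Delta^2$, $\gamma(u)=-i\sinh(ku)/k$ and $\alpha(u)=\cosh(ku)+\Delta\gamma(u)$. Let $\check R$ be the identity on $\uparrow\uparrow$ and $\downarrow\downarrow$, and let it equal
$$\frac1\alpha\begin{pmatrix}1&\gamma\\ \gamma&1\end{pmatrix}$$
on the span of $\uparrow\downarrow$ and $\downarrow\uparrow$. This is the six-vertex solution of (1.1) [4]. One has $\det R^{\mathrm t_1}=\gamma^2(\alpha^2-1)/\alpha^4\not\equiv0$, so (1.2) is Yang–Baxter integrable for every real $\Delta$.

In general, $R^{\mathrm t_1}$ is invertible exactly when $\check R$ is not a sum of fewer than $d^2$ product operators. Theorem 1.1 thus also covers the XYZ chain with three non-zero couplings [4], and the $SU(d)$ chain $h=\mathsf P$.

By Lemma A.1, we may assume that $\check R(u)$ is unitary for real $u$. Fix $\delta>0$ such that $\check R$ is holomorphic near the disc $|u|\le2\delta$ and satisfies $\|\check R(u)-1\|\le1/5$ there. In particular, $\|R(u)^{\pm1}\|\le2$ on this disc.

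Let $V_a$ be an auxiliary copy of $V$. The *line* with rapidity $u$ over an interval $[x,y]$ is
$$T_a(u)=R_{a,y}(u)\cdots R_{a,x+1}(u)R_{a,x}(u).$$
By (1.1), two lines over the same interval satisfy
$$R_{ab}(u-v)\,T_a(u)T_b(v)=T_b(v)T_a(u)\,R_{ab}(u-v).\tag{2.1}$$

### 2.2 The action of a single line

Let $\mathfrak A$ be the norm closure of the algebra of local operators on the chain, and let $\tau$ be the shift by one site to the right.

**Lemma 2.1.** *Let $|u|\le\delta$, let $T$ be the line $T_a(u)$ over $[-M,0]$, and let $X\in\mathrm{End}\,V_a$. Then $\|T^{-1}XT\|\le2\|X\|$. As $M\to\infty$, the operator $T^{-1}XT$ converges in norm to an element of $\mathfrak A$.*

*Proof.* Set $Y_0=X$. Suppose that $Y_j$ acts on $V_a$ and on the sites of $(-j,0]$. Then $Y_j'=\mathsf P_{a,-j}Y_j\mathsf P_{a,-j}$ acts only on the sites of $[-j,0]$. We have
$$R_{a,-j}^{-1}Y_jR_{a,-j}=Y_j'+Y_{j+1},\qquad Y_{j+1}=\check R_{a,-j}^{-1}\,[Y_j',\check R_{a,-j}-1].$$
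Hence $\|Y_{j+1}\|\le\frac12\|Y_j\|$. The operator $Y_j'$ commutes with all the remaining factors of $T$. Therefore $T^{-1}XT=\sum_{j\le M}Y_j'+Y_{M+1}$, which gives both claims. ∎

**Lemma 2.2.** *Let $A$ be a local operator supported on sites $\le\ell$, and let $T$ be the line over $[-M,\ell]$. Each Taylor coefficient of $T^{-1}AT$ at $u=0$ is, for $M$ large, independent of $M$ and supported on finitely many sites $\le\ell$. The resulting formal series is*
$$\Gamma_u(A)=\tau^{-1}\Big(A+iu\mathcal LA+\sum_{k\ge2}u^kD_kA\Big),$$
*where the $D_k$ are linear maps on local operators that commute with $\tau$.*

*Proof.* Moving all the flips to the left gives
$$T=\Pi\,\check R_{\ell-1,\ell}\cdots\check R_{-M,-M+1}\check R_{a,-M},\qquad \Pi=\mathsf P_{a,\ell}\cdots\mathsf P_{a,-M}.$$
For $M$ large, $\Pi^{-1}A\Pi=\tau^{-1}A$. Each further conjugation by a factor $\check R=1-iuh+O(u^2)$ enlarges the support by at most one site, and only at the price of a factor $u$. Factors lying to the right of the support act trivially, so the series does not depend on $\ell$. Its first order term is the commutator with $iH$. ∎

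## 3 An upper bound on $N$ lines in terms of a two-body energy

Let $T_j=T_j(u_j)$, $1\le j\le N$, be lines over $[-M,0]$ with auxiliary spaces $V_1,\dots,V_N$, and put $\mathbf T=T_N\cdots T_1$. Lemma 2.1 cannot simply be iterated, because each line may amplify the tails created by the others. We use (2.1) to decouple the lines. The cost is measured by the pair potential
$$\mathfrak w(u)=\ln^+\big\|\big(R(u)^{\mathrm t_1}\big)^{-1}\big\|,\qquad|u|\le2\delta.$$
Since $(R^{\mathrm t_1})^{-1}$ is meromorphic, $\mathfrak w$ has only finitely many singularities, all of them logarithmic.

### 3.1 Reduction to pair factors

**Proposition 3.1.** *Let $|u_j|\le\delta$, and assume $\mathfrak w(u_k-u_j)<\infty$ for all $j<k$. For every $Z\in\mathrm{End}(V_1\otimes\dots\otimes V_N)$ and every $M$,*
$$\|\mathbf T^{-1}Z\,\mathbf T\|\le e^{CN^2}\,\|Z\|\prod_{j<k}e^{\mathfrak w(u_k-u_j)}.\tag{3.1}$$
*Moreover, $\mathbf T^{-1}Z\mathbf T$ converges in norm, as $M\to\infty$, to an element of $\mathfrak A$.*

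*Proof.* We argue by induction on $N$, the case $N=1$ being Lemma 2.1. Put $\mathbf T'=T_{N-1}\cdots T_1$ and
$$\mathbf R=R_{N,1}(u_N-u_1)\cdots R_{N,N-1}(u_N-u_{N-1}).$$
Repeated use of (2.1) gives $\mathbf R\,\mathbf T=\mathbf T'\,T_N\,\mathbf R$.

Let $X\in\mathrm{End}\,V_N$ and $Y\in\mathrm{End}(V_1\otimes\dots\otimes V_{N-1})$. Then $X$ commutes with $\mathbf T'$, and $Y$ commutes with $T_N$. Hence
$$\mathbf T^{-1}(\mathbf R^{-1}X\mathbf R)\mathbf T=\mathbf R^{-1}(T_N^{-1}XT_N)\mathbf R,\qquad \mathbf T^{-1}Y\mathbf T=\mathbf T'^{-1}Y\mathbf T'.\tag{3.2}$$

Let $E_{pq}$ be the matrix units of $V_N$. We look for a decomposition
$$Z=\sum_{p,q}(\mathbf R^{-1}E_{pq}\mathbf R)\,Y_{pq},\qquad Y_{pq}\in\mathrm{End}(V_1\otimes\dots\otimes V_{N-1}).\tag{3.3}$$
Multiply by $\mathbf R$ on the left and transpose in $V_N$. Then (3.3) becomes
$$(\mathbf RZ)^{\mathrm t_N}=\mathbf R^{\mathrm t_N}\sum_{p,q}E_{qp}Y_{pq}.$$
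The matrix $\mathbf R^{\mathrm t_N}=R_{N,N-1}^{\mathrm t_N}\cdots R_{N,1}^{\mathrm t_N}$ is invertible. So the $Y_{pq}$ exist, and they do not depend on $M$. Transposition in one factor multiplies norms by at most $d$, whence
$$\|Y_{pq}\|\le d\,2^{N-1}\|Z\|\prod_{j<N}e^{\mathfrak w(u_N-u_j)}.$$

Conjugation by $\mathbf T$ is multiplicative, so (3.2) applies to each term of (3.3). By Lemma 2.1, the first factor of each term has norm at most $2\cdot4^{N-1}$ after conjugation. Passing from $N-1$ to $N$ lines thus multiplies the best constant by at most
$$2d^3\,8^{N-1}\prod_{j<N}e^{\mathfrak w(u_N-u_j)}.$$
This proves (3.1).

Finally, $T_N^{-1}E_{pq}T_N$ converges to an element of $\mathfrak A$, and such an element commutes with $\mathbf R$. The convergence therefore follows from the same induction. ∎

### 3.2 Evaluation of the energy

The right-hand side of (3.1) is singular at coinciding rapidities, whereas the left-hand side is not. We can therefore replace the pair interaction by its average.

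**Proposition 3.2.** *On the polydisc $|u_j|<\delta/2$ one has $\|\mathbf T^{-1}Z\mathbf T\|\le e^{CN^2}\|Z\|$ for every $M$. As $M\to\infty$, this operator converges locally uniformly to a holomorphic $\mathfrak A$-valued function.*

*Proof.* Let $\lambda$ be the uniform probability measure on the circle $|u|=\delta$. Its energy
$$\mathcal E=\iint\mathfrak w(u-v)\,d\lambda(u)\,d\lambda(v)$$
is finite, because the singularities of $\mathfrak w$ are logarithmic.

The function $\ln\|\mathbf T^{-1}Z\mathbf T\|$ is subharmonic in each $u_j$. It is thus bounded by its Poisson integral over the torus $|u_j|=\delta$. Seen from a point with $|u_j|<\delta/2$, harmonic measure is at most $3\lambda$. Since $\mathfrak w\ge0$, the bound (3.1) gives
$$\ln\|\mathbf T^{-1}Z\mathbf T\|\le\ln\|Z\|+CN^2+9\binom N2\mathcal E.$$
Convergence holds on a dense set by Proposition 3.1. By Cauchy's estimates the family is equicontinuous on compact sets, so the convergence is locally uniform. ∎

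## 4 The evolution in complex time

### 4.1 The action of $N$ lines on a local operator

Let $O$ be supported on $[1,\ell]$. From now on the lines run over $[-M,\ell]$.

**Lemma 4.1.** *The limit $\Theta_N(u_1,\dots,u_N)=\lim_{M\to\infty}\mathbf T^{-1}O\,\mathbf T$ exists in $\mathfrak A$, locally uniformly for $|u_j|<\delta/2$. It has the following properties.*

1. *$\|\Theta_N\|\le e^{CN(N+\ell)}\|O\|$.*
2. *$\Theta_N$ is a symmetric function.*
3. *If $u_1$ is real, then $\|\Theta_N(u_1,\dots,u_N)\|=\|\Theta_{N-1}(u_2,\dots,u_N)\|$, where $\Theta_0=O$.*

*Proof.* Factorise $\mathbf T=\mathbf T_+\mathbf T_-$, where $\mathbf T_+$ covers $[1,\ell]$ and $\mathbf T_-$ covers $[-M,0]$. Expand $\mathbf T_+^{-1}O\mathbf T_+$ in the $d^{2N}$ matrix units of the auxiliary spaces. The coefficients act on $[1,\ell]$, commute with $\mathbf T_-$, and have norm at most $4^{N\ell}\|O\|$. Proposition 3.2 then gives the convergence and the first property.

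By (2.1), exchanging two consecutive lines conjugates $\mathbf T^{-1}O\mathbf T$ by an operator on the auxiliary spaces. This does not affect a limit lying in $\mathfrak A$, which gives the symmetry.

The third property holds because $T_1$ is unitary for real $u_1$. ∎

### 4.2 Proof of Theorem 1.1

Let $|u|\le\delta/8$ and $\mathrm{Im}\,u>0$. Consider the upper half-disc of radius $\delta/4$. Seen from $u$, its circular arc has harmonic measure $\varpi\le C\,\mathrm{Im}\,u$.

Let $U_1,\dots,U_N$ be independent boundary points of the half-disc, each distributed according to harmonic measure from $u$. Subharmonicity in each variable gives
$$\ln\|\Theta_N(u,\dots,u)\|\le\mathbb E\ln\|\Theta_N(U_1,\dots,U_N)\|.$$

The $U_j$ fall into two species: those on the diameter and those on the arc. By Lemma 4.1, the first species can be deleted without changing the norm. The number $K$ of points of the second species is binomial with parameters $N$ and $\varpi$. Hence
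$$\ln\frac{\|\Theta_N(u,\dots,u)\|}{\|O\|}\le C\,\mathbb E[K(K+\ell)]\le C\,N\varpi\,(N\varpi+1+\ell).$$
The lower half-disc is treated in the same way, and for real $u$ the norm equals $\|O\|$. Therefore
$$G_N(t)=\tau^N\Theta_N(t/N,\dots,t/N)$$
obeys the bound (1.3) on the disc $|t|\le N\delta/8$, with a constant independent of $N$.

By Lemma 2.2, the Taylor series of $\Theta_N(u,\dots,u)$ is $\Gamma_u^N(O)$. The binomial formula shows that the coefficient of $u^n$ in $\tau^N\Gamma_u^N(O)$ equals
$$\binom Nn(i\mathcal L)^nO+O(N^{n-1})\qquad(n\text{ fixed}).$$
The functions $G_N$ are thus locally bounded, and their Taylor coefficients converge to those of $e^{it\mathcal L}O$. So $G_N(t)\to e^{it\mathcal L}O$, which proves (1.3).

In a stationary state, for $y\ge0$,
$$\int e^{\pm2y\omega}d\nu_O\le\|e^{\pm y\mathcal L}O\|^2\le\|O\|^2e^{2Cy(y+\ell)}.$$
Markov's inequality with $y=\Omega/2C$ gives (1.4). ∎

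## 5 Magnon form factors of the XXZ chain

We now take $h$ as in (1.2). The aim is to construct linear functionals on local operators that are eigenvectors of $\mathcal L$.

### 5.1 The definition

Let $|y\rangle$ be the configuration with down spins, or magnons, at $y_1<\dots<y_p$. For $z\in(\mathbb C^*)^p$, the Bethe wave function [4] is
$$\psi_z(y)=\sum_{\pi\in\mathfrak S_p}\mathcal A_\pi(z)\prod_jz_{\pi(j)}^{y_j},\qquad \mathcal A_\pi(z)=\mathrm{sgn}(\pi)\prod_{j<k}s(z_{\pi(j)},z_{\pi(k)}),$$
where $s(z,z')=1-2\Delta z+zz'$. On the infinite chain it satisfies, pointwise,
$$H\psi_z=E(z)\psi_z,\qquad E(z)=\sum_j(z_j+z_j^{-1}-2\Delta).$$

Take also $w\in(\mathbb C^*)^q$, and assume that no non-trivial monomial in $(z,w)$ equals $1$. For $A$ supported on $J=(r,r']$ and $M,M'$ large, set
$$S_A(M,M')=\sum_{x,y\subset(-M,M']}\psi_w(x)\,\langle x|A|y\rangle\,\psi_z(y).$$

Magnons outside $J$ occupy the same sites in $x$ and in $y$. We call them spectators and number them from the outside in. In the term indexed by permutations $\pi,\pi'$, the spectators on the left and on the right carry the respective factors
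$$\zeta_i=z_{\pi(i)}w_{\pi'(i)},\qquad\zeta_i'=z_{\pi(p+1-i)}w_{\pi'(q+1-i)}.$$
Summing the geometric series, starting from the outermost spectator, gives
$$\sum_{-M<x_1<\dots<x_k\le r}\ \prod_i\zeta_i^{x_i}=g_k^-+\sum_{i=1}^kc_i\,(\zeta_1\cdots\zeta_i)^{-M},$$
with $c_i$ independent of $M$. There is a similar formula for $k'$ spectators on the right. The constant terms are
$$g_k^-=\frac{(\zeta_1\cdots\zeta_k)^{r+1}}{\prod_{i\le k}(\zeta_1\cdots\zeta_i-1)},\qquad g_{k'}^+=(\zeta'_1\cdots\zeta'_{k'})^{r'}\prod_{i\le k'}\frac{\zeta_1'\cdots\zeta_i'}{1-\zeta_1'\cdots\zeta_i'}.$$

So $S_A$ is a finite linear combination of functions $a^Mb^{M'}$. We define the *form factor* $F_A=F_A^{p,q}(z,w)$ as the coefficient of the constant function. It is linear in $A$ and independent of the choice of $J$. Explicitly, it is the rational function
$$F_A=\sum_{\pi,\pi'}\mathcal A_\pi(z)\,\mathcal A_{\pi'}(w)\sum_{k,k'}g_k^-\,g^+_{k'}\,B^{\pi\pi'}_{kk'}.\tag{5.1}$$
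Here $B^{\pi\pi'}_{kk'}$ is the matrix element of $A$ between the plane waves of the remaining magnons, restricted to $J$. It is a Laurent polynomial. On the unit torus its modulus is at most $2^{|J|}\|A\|$.

### 5.2 Properties of the form factors

**Lemma 5.1.** *One has $F_{\mathcal LA}=(E(w)-E(z))\,F_A$. In particular, $F^{p,q}_1=0$ for $(p,q)\neq(0,0)$.*

*Proof.* Let $H'$ be the sum of the bond terms inside $(-M,M']$. It is a real symmetric matrix, and $\mathcal LA=[H',A]$.

On this interval, $H'\psi_z-E(z)\psi_z$ vanishes unless a magnon sits at an end site. If one sits at the left end, the missing bond contributes
$$\Delta\psi_z(y)-\psi_z(y_1-1,y_2,\dots).$$
The right end is analogous, and the same holds for $\psi_w$.

Thus $S_{\mathcal LA}-(E(w)-E(z))S_A$ consists of sums in which an outermost spectator is pinned at an end. Each term of such a sum carries a factor $(\zeta_1\cdots\zeta_i)^{-M}$ or $(\zeta'_1\cdots\zeta'_i)^{M'}$ with $i\ge1$. There is therefore no constant term. The second claim follows from $\mathcal L1=0$. ∎

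**Lemma 5.2.** *The function*
$$\widehat F_A=F_A\prod_{j,l}(1-z_jw_l)$$
*is a Laurent polynomial. Its span in each variable is at most $C(p+q)$, with $C$ depending only on $J$.*

*Proof.* By (5.1), the poles of $F_A$ are at most simple. They lie on the irreducible divisors
$$\prod_{j\in I}z_j\prod_{l\in I'}w_l=1,\qquad|I|=|I'|.$$
We have to exclude those with $|I|\ge2$.

Let $G_k(z,w)$ be the constant term of $\sum_{x\subset(-M,0]}\psi_w(x)\psi_z(x)$, for $k$ magnons. In (5.1), sum first over the orderings of the variables carried by the left spectators, and likewise on the right. This writes $F_A$ as a combination, with Laurent polynomial coefficients, of products of a function $G_k$ and its analogue for a right half-line. We treat $G_k$, the other case being the mirror image.

Apply the argument of Lemma 5.1 on the interval $(-M,0]$. It shows that $(E(z)-E(w))G_k$ is the constant term of
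$$\sum_{x\subset(-M,-1]}\big[\psi_w(x,0)\,\psi_z(x,1)-\psi_w(x,1)\,\psi_z(x,0)\big],$$
where $x$ has $k-1$ elements. Expanding in the last magnon turns this into a combination of functions $G_{k-1}$ with Laurent polynomial coefficients.

By induction on $k$, the product $(E(z)-E(w))G_k$ has no pole on a divisor with $|I|\ge2$. The function $E(z)-E(w)$ does not vanish identically on such a divisor. Indeed, give two variables of $I$ the values $\xi$ and $1/\xi$, and set all the other variables equal to $1$. Hence $G_k$ has no pole there.

The bound on the span follows from the growth of (5.1) as one variable tends to $0$ or to $\infty$. ∎

**Lemma 5.3.** *One has*
$$(1-\xi\xi')\,F_A^{p+1,q+1}\big((z,\xi),(w,\xi')\big)\Big|_{\xi'=1/\xi}=D(\xi;z,w)\,F_A^{p,q}(z,w),$$
*where*
$$D=\prod_js(z_j,\xi)\prod_ls(w_l,\xi^{-1})-(-1)^{p+q}\prod_js(\xi,z_j)\prod_ls(\xi^{-1},w_l).$$

*Proof.* A term of (5.1) is singular at $\xi\xi'=1$ only if the pair $(\xi,\xi')$ is carried by the outermost spectator on one of the two sides.

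Suppose it is on the right. At $\zeta_1'=1$, the product $(1-\zeta_1')g^+_{k'}$ reduces to $g^+_{k'-1}$ of the remaining spectators. Placing $\xi$ and $\xi'$ last in the amplitudes $\mathcal A$ produces the first term of $D$.

Suppose it is on the left. At $\zeta_1=1$, the product $(1-\zeta_1)g^-_k$ reduces to $-g^-_{k-1}$. Placing $\xi$ and $\xi'$ first produces the sign $(-1)^{p+q}$ and the second product. ∎

**Lemma 5.4.** *If the local operator $O$ is not a multiple of the identity, then $F_O^{p_0,q_0}\not\equiv0$ for some $(p_0,q_0)\ne(0,0)$.*

*Proof.* By Lemma 5.1, we may subtract a multiple of the identity from $O$. We can thus write it as a finite non-zero sum
$$O=\sum_{(x,y)\ne(\emptyset,\emptyset)}c_{xy}\prod_{j\in x}\sigma_j^-\prod_{j\in y}\sigma_j^+,$$
where $\sigma^-$ creates a magnon.

Among the non-zero terms, choose $(q_0,p_0)=(|x|,|y|)$ with $p_0+q_0$ minimal. For configurations of these sizes, minimality gives $\langle x|O|y\rangle=c_{xy}$. Hence $F_O^{p_0,q_0}$ is the finite sum $\sum c_{xy}\psi_w(x)\psi_z(y)$.

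Since $s(0,0)=1$, the homogeneous part of lowest degree of $\psi_w(x)\psi_z(y)$ is $\det(w_j^{x_k})\det(z_j^{y_k})$. These Laurent polynomials are linearly independent. So the terms with $\sum x_k+\sum y_k$ minimal cannot cancel. ∎

## 6 The logarithmic energy of the form factors

Fix $\Delta\ne0$, a non-scalar local operator $O$, and $(p_0,q_0)$ as in Lemma 5.4. Constants may now depend on $\Delta$ and $O$. We write $\mathfrak m(f)$ for the Mahler measure of $f$, that is, the exponential of the mean of $\ln|f|$ over the unit torus. It is multiplicative, and $\mathfrak m(1-z_jw_l)=1$.

### 6.1 A lower bound on the scale $N^2$

**Proposition 6.1.** *For all $N\ge1$, one has $\mathfrak m\big(\widehat F_O^{\,p_0+N,\,q_0+N}\big)\ge e^{-CN^2}$.*

*Proof.* Let $p+q\ge1$. By Lemma A.2(1), setting the variables $z_j$ and $w_l$ to zero does not increase $\mathfrak m(D)$. What remains of $D$ is
$$1-(-1)^{p+q}(1-2\Delta\xi)^p(1-2\Delta\xi^{-1})^q.$$
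If $p\geq1$, its highest coefficient has modulus $|2\Delta|^p$. If $p=0$, its lowest coefficient has modulus $|2\Delta|^q$. Hence
$$\mathfrak m(D)\ge\min(1,2|\Delta|)^{p+q}.$$
This is the only place where $\Delta\ne0$ is used.

By Lemma 5.3, the restriction of $\widehat F_O^{\,p+1,q+1}$ to $\xi'=1/\xi$ equals
$$D\,\widehat F_O^{\,p,q}\prod_l(1-\xi w_l)\prod_j(1-z_j/\xi).$$
Apply Lemma A.2(2) in the variable $\xi'$, use the bound on the span from Lemma 5.2, and average over the other variables. This gives
$$\mathfrak m\big(\widehat F_O^{\,p+1,q+1}\big)\ge e^{-C(p+q)}\,\mathfrak m\big(\widehat F_O^{\,p,q}\big).$$
Now iterate $N$ times, starting from $\mathfrak m(\widehat F_O^{\,p_0,q_0})>0$. ∎

### 6.2 A lower bound on polynomials of $\mathcal L$

**Proposition 6.2.** *There is $C>0$ such that, for every $n\ge1$ and every polynomial $Q(\omega)=\prod_{i=1}^n(\omega-\lambda_i)$,*
$$\|Q(\mathcal L)O\|\ge e^{-Cn}\prod_{i=1}^n\big(\sqrt n+|\lambda_i|\big).$$

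*Proof.* Let $N=\lceil\sqrt n\,\rceil$, $(p,q)=(p_0+N,q_0+N)$ and $A=Q(\mathcal L)O$. The support of $A$ lies in an interval of length at most $Cn$. By Lemma 5.1,
$$F_A=Q(\omega)\,F_O,\qquad\omega=E(w)-E(z).\tag{6.1}$$

We average the logarithm of (6.1) over a random point of the torus. The $z_j$ are uniform on the unit circle. We take $w_l=e^{i(\theta+\eta_l)}$, with $\theta$ uniform on $[\pi/4,3\pi/4]$ and the $\eta_l$ uniform on $[-\pi/8,\pi/8]$. All these variables are independent. The law of $(z,w)$ then has density at most $8^q$ with respect to Haar measure.

*The left-hand side.* The sum (5.1) has at most $e^{CN^2}$ terms, and on the torus its amplitudes are bounded by $e^{CN^2}$. Under Haar measure, the partial products $\zeta_1\cdots\zeta_i$ and $\zeta'_1\cdots\zeta'_i$ that occur in one term are independent and uniform. The Haar mean of $|g_k^-g_{k'}^+|^{1/2}$ is therefore at most $C^N$.

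Since the square root is subadditive, $\mathbb E|F_A|^{1/2}\le e^{Cn}\|A\|^{1/2}$. Jensen's inequality gives
$$\mathbb E\ln|F_A|\le\ln\|A\|+Cn.$$

*The factor $F_O$.* Each $\ln|1-z_jw_l|$ has mean zero, because $z_j$ is uniform. Given $\theta$, the $w_l$ are independent and uniform on an arc of length $\pi/4$. Apply Lemma A.2(3) to each of them in turn, and then Proposition 6.1:
$$\mathbb E\ln|F_O|=\mathbb E\ln|\widehat F_O|\ge\ln\mathfrak m(\widehat F_O)-CN^2\ge-C'n.$$

*The factor $Q(\omega)$.* The variable $\omega$ is real, and $|\omega|\le CN$. For fixed $z$ and $\eta$ it is monotone in $\theta$, with
$$|\partial_\theta\omega|=2\sum_l\sin(\theta+\eta_l)\ge2q\sin(\pi/8).$$
Its law therefore has density at most $C/N$. It follows that
$$\mathbb E\ln|\omega-\lambda|\ge\ln(N+|\lambda|)-C'\qquad\text{for all }\lambda\in\mathbb C.$$
Indeed, the density bound gives this when $|\lambda|\le2CN$, and otherwise $|\omega-\lambda|\ge|\lambda|/2$.

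Inserting the three estimates into (6.1) proves the claim. ∎

## 7 The large-$n$ behaviour of the moments and of the Lanczos coefficients

We prove Theorem 1.2. Constants may now also depend on $\beta$.

The operator $Q(\mathcal L)O$ is supported on at most $Cn$ consecutive sites. Lemma A.3 and Proposition 6.2 thus give, for every monic $Q$ of degree $n\ge1$ with roots $\lambda_i$,
$$\Big(\int|Q|^2d\nu_O\Big)^{1/2}\ge e^{-C_1n}\prod_i\big(\sqrt n+|\lambda_i|\big).\tag{7.1}$$

*Moments.* By (7.1), $\mu_{2n}\ge\mathcal N_n^2\ge(cn)^n$. Cauchy's estimate for (1.3) on the circle $|t|=\sqrt n$ gives
$$\|\mathcal L^nO\|\le n!\,n^{-n/2}e^{Cn}\le(C'\sqrt n)^n.$$
Since $\mu_{2n}\le\|\mathcal L^nO\|^2$, the first statement follows.

*Tails.* The upper bound follows from (1.4). For the lower bound, the Paley–Zygmund inequality and the first statement give
$$\nu_O\big(|\omega|\ge\sqrt{cn/2}\,\big)\ge\nu_O\big(\omega^{2n}\ge\mu_{2n}/2\big)\ge\frac{\mu_{2n}^2}{4\mu_{4n}}\ge e^{-Cn}.$$
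It remains to take $n=\lceil2\Omega^2/c\rceil$.

*Lanczos coefficients.* We have $b_1\cdots b_n=\mathcal N_n\ge(c\sqrt n)^n$, which is the lower bound.

For the upper bound, let $Q$ be the monic polynomial that realises $\mathcal N_n$. For $|\omega|\ge\sqrt n$, the inequality (7.1) gives
$$|Q(\omega)|\le\Big(\frac{|\omega|}{\sqrt n}\Big)^n\prod_i\big(\sqrt n+|\lambda_i|\big)\le\Big(\frac{e^{C_1}|\omega|}{\sqrt n}\Big)^n\mathcal N_n.$$
Use $\omega Q$ as a trial polynomial for $\mathcal N_{n+1}$, and split the integral at $|\omega|=B\sqrt n$, where $B\ge1$. On the outer part, insert the factor $(\omega^2/B^2n)^n\ge1$. This gives
$$b_{n+1}^2\le B^2n+\frac{e^{2C_1n}\,\mu_{4n+2}}{B^{2n}\,n^{2n}}.$$
Since $\mu_{4n+2}\le(3Cn)^{2n+1}$, the last term is at most $n$ for a suitable $B$ independent of $n$. Together with $b_1^2\le\mu_2$, this gives $b_n\le C\sqrt n$.

Finally, if $k$ of the coefficients $b_1,\dots,b_n$ are smaller than $\varepsilon\sqrt n$, then $c^n\le\varepsilon^kC^{n-k}$. This is the last assertion of the theorem. ∎

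## 8 Conclusion

The Yang–Baxter equation lowers the growth of local operators in imaginary time from doubly exponential to Gaussian. In the interacting XXZ chain this order is attained by every non-scalar local operator. Theorem 1.1 also provides a test of integrability: if the moments of some local operator are not bounded by $(Cn)^n$, the chain has no regular non-degenerate $R$-matrix.

Three questions remain open. The first is the value of the Gaussian rate, which would require the exact energies in Sections 3 and 6 rather than their order. The second is a lower bound on each individual $b_n$. The third is a lower bound for chains without a ferromagnetic reference state, such as the XYZ chain.

## A Auxiliary results

### A.1 Unitarity of the $R$-matrix

**Lemma A.1.** *Let $\check R$ satisfy (1.1) with $h=h^*$. After multiplication by a holomorphic scalar function $1+O(u^2)$, the matrix $\check R(u)$ is unitary for small real $u$.*

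*Proof.* Choose the scalar so that $\det\check R(u)=e^{-iu\,\mathrm{tr}\,h}$. The function $(\check R(\bar u)^*)^{-1}$ also satisfies (1.1) and has the same determinant.

Suppose that the two solutions first differ at order $u^n$, by a matrix $X$. Then $n\ge2$ and $\mathrm{tr}\,X=0$. Differentiating (1.1) in $v$ at $v=0$ gives
$$\check R_{12}\check R_{23}'-\check R_{12}'\check R_{23}=i\big(\check R_{12}\check R_{23}h_{12}-h_{23}\check R_{12}\check R_{23}\big).$$
Comparing the coefficients of $u^{n-1}$ for the two solutions yields $X_{23}=X_{12}$. So $X$ is scalar, and hence zero. The two solutions therefore coincide. ∎

### A.2 Inequalities for the Mahler measure

The following facts are classical [16].

**Lemma A.2.** *Let $f$ be a non-zero Laurent polynomial in one variable, of span $e$.*

1. *Its highest and lowest coefficients have modulus at most $\mathfrak m(f)$. In particular, $|f(0)|\le\mathfrak m(f)$ if $f$ is a polynomial.*
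2. *$|f|\le2^e\,\mathfrak m(f)$ on the unit circle.*
3. *The mean of $\ln|f|$ over an arc of length $\pi/4$ is at least $\ln\mathfrak m(f)-Ce$, with an absolute constant $C$.*

*Proof.* By multiplicativity it suffices to take $f(\xi)=\xi-a$, for which $\mathfrak m(f)=\max(1,|a|)$. The first two statements are then immediate. The third follows from $|\xi-a|\ge|a|/2$ when $|a|\ge2$, and from the local integrability of the logarithm when $|a|\le2$. ∎

### A.3 Local faithfulness of Gibbs states

We use two results of Araki [2]. First, the Gibbs states of finite intervals $\Lambda$ converge to a stationary state. Second, $\|e^{sH_\Lambda}h_{x,x+1}e^{-sH_\Lambda}\|$ is bounded uniformly in $\Lambda$ and $x$, and locally uniformly in $s\in\mathbb R$.

**Lemma A.3.** *In the Gibbs state at $\beta<\infty$, every operator $A$ supported on a non-empty interval $J$ satisfies $\langle A^*A\rangle\ge e^{-C|J|}\|A\|^2$.*

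*Proof.* Let $W$ be the sum of the two bond terms that join $J$ to its complement in $\Lambda$, and let $H_0=H_\Lambda-W$. The operator $U(s)=e^{sH_0}e^{-sH_\Lambda}$ solves
$$U'=-U\,e^{sH_\Lambda}We^{-sH_\Lambda}.$$
By Grönwall's lemma, $U(\beta/2)$ and its inverse are bounded uniformly in $\Lambda$ and $J$.

Now $e^{-\beta H_\Lambda/2}=e^{-\beta H_0/2}U(\beta/2)$. So the expectations of $A^*A$ in the Gibbs states of $H_\Lambda$ and of $H_0$ agree up to a bounded factor. The second state restricts on $J$ to the Gibbs state of that interval, whose density matrix is at least $(d\,e^{2\beta\|h\|})^{-|J|}$. ∎

## B Notations

- $C$ and $c$ denote positive constants that may change from line to line. In Sections 2–4 they depend only on $\check R$.
- $\|\cdot\|$ is the operator norm, and $\ln^+=\max(\ln,0)$.
- $X^{\mathrm t_a}$ is the transpose of $X$ in the tensor factor $V_a$.
- Intervals of sites are intervals of $\mathbb Z$, and $|J|$ is the number of sites in $J$.
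- The span of a Laurent polynomial in a variable is the difference between its highest and lowest exponents in that variable.
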